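\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{lemmaA}{Lemma A.1}
\newtheorem*{lemmaB}{Lemma B.1}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\wt}{\widetilde}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\tr}{\operatorname{tr}}

\title{Fundamental groups of open 4-manifolds with positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the fundamental group of a complete 4-manifold with uniformly positive isotropic curvature is the fundamental group of a graph of finite groups. Thus it is free if it is torsion-free, and virtually free if it is finitely generated. No other bound on the curvature, and no bound on the injectivity radius, is assumed. If the manifold is the interior of a compact one, then it is finitely covered by the complement of a finite graph in a closed manifold homotopy equivalent to $\Sp^4$ or to a connected sum of copies of $\Sp^3\times\Sp^1$. Every finite graph occurs, so Huang's connected sum decomposition does not extend beyond bounded geometry. The proof uses $\mu$-bubbles, the heat flow on 2-forms and an integrality argument.
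\end{abstract}

\section{Introduction}

In [Hu1] Huang showed that a complete 4-manifold with uniformly positive isotropic curvature, bounded geometry and no essential incompressible space form is a possibly infinite connected sum of copies of $\Sp^4$, $\mathbb{RP}^4$ and the two $\Sp^3$-bundles over $\Sp^1$. Manifolds containing such space forms are treated in [Hu2]. Bounded geometry is needed there to run the Ricci flow, and one would like to know what the curvature condition implies by itself. In the parallel problem for scalar curvature in dimension three, Wang [W] showed that the connected sum decomposition of [BBM] does not depend on bounded geometry. We will see that Huang's decomposition does depend on it, but that the fundamental group still splits completely over finite groups. Our main result is

\begin{theorem}\label{main}
Let $X$ be a complete, connected 4-manifold with uniformly positive isotropic curvature. Then $\pi_1(X)$ is the fundamental group of a graph of finite groups. In particular $\pi_1(X)$ is free if it is torsion-free, and virtually free if it is finitely generated.
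\end{theorem}

\noindent (The graph may be infinite. Every countable free group occurs, as one sees from connected sums of copies of $\Sp^3\times\Sp^1$. The theorem excludes not only $\Z^2$ and surface groups, but also locally free groups such as $\Z[1/2]$.)

Recall ([MM]) that $X$ has positive isotropic curvature (PIC) if
\[
K(e):=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0
\]
for every orthonormal 4-frame $e$, and uniformly PIC if $\inf K(e)>0$. In dimension four let $a_1\le a_2\le a_3$ and $c_1\le c_2\le c_3$ be the eigenvalues of $W_++\frac{R}{12}$ and $W_-+\frac R{12}$. Then PIC means that $a_1+a_2$ and $c_1+c_2$ are positive, and uniformly PIC means that they have a positive lower bound. The latter implies $\inf R>0$.

To state our other results we need a class of sets. A 1-handlebody in a manifold $N$ is a compact smooth domain built from 0-handles and 1-handles. We call a compact set $\Lambda\subset N$ \emph{thin} if $\Lambda=\bigcap H_i$, where the $H_i$ are 1-handlebodies and $H_{i+1}\subset \Int H_i$. Finite graphs with smooth edges are thin. Our graphs may be disconnected or empty, and $\#_0(\Sp^3\times\Sp^1)$ means $\Sp^4$.

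\begin{theorem}\label{top}
Let $X$ be as in Theorem \ref{main}.

(i) If $X$ is the interior of a compact smooth manifold, then a finite cover of $X$ is diffeomorphic to $N\setminus G$, where $G$ is a finite graph and $N$ is a closed smooth manifold homotopy equivalent to $\#_k(\Sp^3\times\Sp^1)$ for some $k\ge0$. If $k\le1$, then $N$ is homeomorphic to $\#_k(\Sp^3\times\Sp^1)$.

(ii) In all cases the universal cover of $X$ is homotopy equivalent to $\Sp^4\setminus\Lambda$ for some thin set $\Lambda$.
\end{theorem}

The sets $G$ and $\Lambda$ are subject to no further restriction:

\begin{theorem}\label{ex}
Let $N$ be a closed manifold of dimension $n\ge4$ with PIC, and let $\Lambda\subset N$ be thin. Then $N\setminus\Lambda$ admits a complete metric with uniformly PIC.
\end{theorem}

\noindent By [MW] this applies to $N=\#_k(\Sp^3\times\Sp^1)$. The simplest example is $\Sp^4\setminus\Sp^1=\Sp^2\times\R^2$. It is simply connected with $\pi_2\ne0$, so it is not one of the connected sums in [Hu1].

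The proofs of Theorems \ref{main} and \ref{top} use only that $X$ is complete, has PIC and satisfies $\inf R>0$. We do not obtain a classification up to diffeomorphism: we do not know whether $N$ in Theorem \ref{top} is diffeomorphic to $\#_k(\Sp^3\times\Sp^1)$. Nor do we know whether the condition $\inf R>0$ can be dropped.

Gromov [G1] and Schoen [S] conjectured that a closed manifold with PIC has virtually free fundamental group, and more strongly that it is finitely covered by a sphere or a connected sum of copies of $\Sp^{n-1}\times\Sp^1$. In dimension four this was proved by Ricci flow in the work of Hamilton [H], Chen-Zhu [CZ] and Chen-Tang-Zhu [CTZ]. In higher dimensions the classification begun by Brendle [B] was recently completed by Brendle-Tsiamis [BT]; see the references there. The classifications of open manifolds in [Hu1], [Hu2] and [Hu3] all assume bounded geometry. Gromov proposed a different route, which would apply to all complete manifolds, through a uniform bound on the radius of stable minimal disks and on the Urysohn 1-width; compare Ramachandran-Wolfson [RW]. Chow and Wang [CW] have shown that these bounds are false. Theorem \ref{main} proves the conjecture on the fundamental group for all complete 4-manifolds with uniformly PIC in spite of this.

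Theorem \ref{ex} has two close predecessors. The examples of [CW] are modeled on conformal changes of $\mathbb{H}^2\times\Sp^{n-2}$, as is our metric near a circle. Deng [D] removed the intersection of a nested tower from $\Sp^n$ to obtain contractible, complete, conformally flat manifolds with positive scalar curvature. For $n=4$ these have PIC, but no uniform lower bound is obtained there.

We now describe the proof of Theorem \ref{main}. Since the metric near infinity is arbitrary, we have no decay estimates there. We rely on two bounds which are uniform. First, $X$ is exhausted by Gromov's $\mu$-bubbles [G2], as in Chodosh-M\'aximo-Mukherjee [CMM], and their second homotopy groups are generated by spheres of bounded area. Second, by the Bochner formula on 2-forms (cf. [MW]) and semigroup domination (compare [ER]), such a sphere bounds a locally finite real chain in the universal cover. The mass of this chain over a fixed compact subset of $X$ is bounded, however far out the sphere lies. We round the chain to an integral one. A compactness argument for integral chains of bounded mass then shows that it can be made to avoid the compact set altogether. This is the main step. Together with summable flows on a Cayley graph, again produced by the heat equation, it shows that $\pi_1(X)$ has rational cohomological dimension at most one. A theorem of Dunwoody [Du] finishes the proof.

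Section 2 contains the two bounds, and Section 3 the main step. Theorem \ref{main} is proved in Section 4, and Theorems \ref{top} and \ref{ex} in Section 5. Appendix A gives a criterion for a group to be virtually free, and Appendix B constructs a conformal factor along a circle.

\section{Exhaustions and primitives on open 4-manifolds with PIC}

In Sections 2 and 3, $X$ is a complete, connected, oriented 4-manifold with PIC, scaled so that $R\ge3$. Let $\Gamma=\pi_1(X)$ and let $\wt X$ be the universal cover. For $A\subset X$ we write $\wt A$ for the full preimage of $A$ in $\wt X$, which may be disconnected. Chains are finite unless stated otherwise.

\begin{lemma}\label{exh}
There are compact, connected, smooth domains $K_j$ $(j\ge1)$ exhausting $X$, with $K_j\subset\Int K_{j+1}$, such that every component $Y$ of $\Sigma_j:=\partial K_j$ has the following properties.

(i) $Y$ is a connected sum of spherical space forms and copies of $\Sp^2\times\Sp^1$. In particular $\pi_1(Y)$ is virtually free.

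(ii) $\pi_2(Y)$ is generated as a $\pi_1(Y)$-module by finitely many immersed spheres of area at most $4\pi$.
\end{lemma}

\begin{proof}
If $X$ is compact take $K_j=X$. Otherwise we use the construction of [G2, \S3.7.2]; see [CMM, Section 3] for details. Outside a given compact connected set choose a compact band carrying a smooth function $\rho$ which runs from $-\pi/2$ to $\pi/2$ and has $|\nabla\rho|\le1/2$. Put $h=-\tan\rho$, so that $h^2-2|\nabla h|\ge-1$. The $\mu$-bubble with prescribed mean curvature $h$ is a smooth closed hypersurface bounding a compact domain, and we keep the component of this domain which contains the given set. On each boundary component $Y$ the stability inequality gives
\[
\int_Y|\nabla\varphi|^2+\tfrac12R_Y\varphi^2\ \ge\ \tfrac12\int_Y(R+h^2-2|\nabla h|)\varphi^2\ \ge\ \int_Y\varphi^2
\]
for all $\varphi$. So $Y$ is conformal to a metric of positive scalar curvature, and (i) follows from Perelman's work [P]. Moreover the first eigenfunction $u>0$ satisfies
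\begin{equation}\label{eig}
-\Delta_Yu+\tfrac12R_Yu\ge u .
\end{equation}

By Meeks-Yau [MY, Theorem 7], $\pi_2(Y)$ is generated as a module by finitely many immersed spheres which minimize area in their homotopy classes for the metric $u\,g_Y$. Such a sphere $S$ is stable for the functional $\int_Su\,dA$. Put $f=\log u$, and let $\nu$, $H$ and $A$ be the unit normal, mean curvature and second fundamental form of $S$ in $(Y,g_Y)$. Then $H=-\partial_\nu f$, and
\[
0\le\int_S\Big(|\nabla\varphi|^2+\big(\nabla^2f(\nu,\nu)-\mathrm{Ric}_Y(\nu,\nu)-|A|^2\big)\varphi^2\Big)u .
\]
Here $\nabla^2f(\nu,\nu)=u^{-1}\Delta_Yu-|\nabla^Sf|^2-\Delta_Sf$. By the Gauss equation $\mathrm{Ric}_Y(\nu,\nu)+|A|^2\ge\frac12R_Y-K_S$, where $K_S$ is the Gauss curvature. Taking $\varphi=u^{-1/2}$ and using (\ref{eig}) we get
\[
0\le\int_S\big(-\tfrac34|\nabla^Sf|^2-1+K_S\big)\le4\pi-\mathrm{Area}(S).\qedhere
\]
\end{proof}

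Let $\mathcal S_j$ be the set of all lifts to $\wt\Sigma_j$ of the spheres in Lemma \ref{exh}(ii).

\begin{lemma}\label{cov}
The spheres in $\mathcal S_j$ span $H_2(\wt\Sigma_j;\Q)$. A 1-cycle in $\wt\Sigma_j$ which has intersection number zero with each of them vanishes in $H_1(\wt\Sigma_j;\Q)$.
\end{lemma}

\begin{proof}
A finite system of embedded spheres cuts $\Sigma_j$ into punctured spherical space forms. Its lifts cut $\wt\Sigma_j$ into compact pieces of the same kind. Each piece has $H_1(\,\cdot\,;\Q)=0$, and its boundary spheres span $H_2(\,\cdot\,;\Q)$. By the Mayer-Vietoris sequence the lifted spheres span $H_2(\wt\Sigma_j;\Q)$, and each of them is a combination of members of $\mathcal S_j$. The same sequence identifies $H_1(\wt\Sigma_j;\Q)$ with the space of finite cycles in the dual graph. The coefficient of an edge in such a cycle is its intersection number with the corresponding sphere.
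\end{proof}

The next lemma is the only place where PIC is used. The Weitzenb\"ock formula on 2-forms reads $dd^*+d^*d=\nabla^*\nabla+\mathcal B$, where $\mathcal B=\frac R3-2W_\pm$ on $\Lambda^2_\pm$. The lowest eigenvalues of these two blocks are $2(a_1+a_2)$ and $2(c_1+c_2)$. Fix a smooth bounded function $w>0$ on $X$ with $\mathcal B\ge w$.

\begin{lemma}\label{prim}
On any covering space of $X$ there is a linear map $\beta\mapsto\xi$, commuting with deck transformations, from closed compactly supported smooth 2-forms to smooth 2-forms, such that
\[
d\xi=0,\qquad dd^*\xi=\beta,\qquad \int w|\xi|\le\int|\beta| .
\]
In particular every closed compactly supported 2-form is exact.
\end{lemma}

\begin{proof}
Let $\Delta_H=dd^*+d^*d$ and $\beta_t=e^{-t\Delta_H}\beta$. By completeness the semigroup commutes with $d$, so $d\beta_t=0$. By semigroup domination [HSU] we have $|\beta_t|\le U_t$ pointwise, where $U_t=e^{-t(\nabla^*\nabla+w)}|\beta|$. For the Dirichlet problem on a compact domain the corresponding solution satisfies $\frac d{dt}\int U_t\le-\int wU_t$. Exhausting by such domains and using monotone convergence we obtain
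\[
\int_0^\infty\!\!\int w|\beta_t|\,dt\le\int|\beta| .
\]
Hence $\xi=\int_0^\infty\beta_t\,dt$ converges in $L^1_{loc}$ and satisfies the asserted estimate. Also $\beta_T\to0$ in $L^1_{loc}$ along some sequence $T\to\infty$. Since $\Delta_H\int_0^T\beta_t\,dt=\beta-\beta_T$, we have $\Delta_H\xi=\beta$ and $d\xi=0$ in the sense of distributions. So $\xi$ is smooth and $dd^*\xi=\beta$.
\end{proof}

Fix a smooth triangulation of $X$ in which all the $K_j$ are subcomplexes. Orient its simplices and lift it to $\wt X$. We write $\delta$ for the simplicial coboundary. For a real 1-cochain $a$ on $\wt X$ put
\[
\|a\|_m=\sum_{e\subset\wt K_m}|a(e)| .
\]
This seminorm is $\Gamma$-invariant. For a closed compactly supported 2-form $\beta$ on $\wt X$ define the 1-cochain $\mathsf P\beta$ by $\mathsf P\beta(e)=\int_ed^*\xi$. Then $\mathsf P$ is linear and $\Gamma$-equivariant, and $\delta\mathsf P\beta(\sigma)=\int_\sigma\beta$ for every triangle $\sigma$.

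\begin{lemma}\label{l1}
We have $\|\mathsf P\beta\|_m<\infty$ for all $m$. There is a constant $C_m$ such that $\|\mathsf P\beta\|_m\le C_m\int|\beta|$ whenever $\beta$ vanishes on $\wt K_{m+1}$.
\end{lemma}

\begin{proof}
Cover $K_m$ by finitely many small balls $B$ whose doubles are evenly covered and lie in $K_{m+1}$. If $\beta$ vanishes on the double $2B'$ of a lift $B'$ of $B$, then $\xi$ is harmonic there, and $\sup_{B'}|d^*\xi|\le C\int_{2B'}|\xi|$. The constant does not depend on the lift. The balls $2B'$ have bounded overlap, each $B'$ meets a bounded number of edges, and $w$ has a positive lower bound on $K_{m+1}$. Summing over the lifts gives the second assertion. The first follows in the same way, because only finitely many of the $2B'$ meet the support of $\beta$.
\end{proof}

\section{Moving small spheres to infinity}

We call a cochain on $\wt X$ \emph{admissible} if its restriction to each $\wt K_m$ has finite support. An integral 1-cochain $n$ is admissible exactly when $\|n\|_m<\infty$ for all $m$. Recall that an equivariant $\Q\Gamma$-valued cochain is determined by its coefficient of $1\in\Gamma$. In this way admissible rational cochains compute $H^*(X;\Q\Gamma)$, and finitely supported rational cochains on $\wt K_j$ compute $H^*(K_j;\Q\Gamma)$.

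Let $j\ge3$ and $S\in\mathcal S_j$. Choose a finitely supported integral 2-cocycle $b_S$ on $\wt X$ which vanishes on $\wt K_{j-1}$ and represents the Poincar\'e dual of $S$ in
\[
H^2_c(\wt X,\wt K_{j-1};\Z)\cong H_2(\wt X\setminus\wt K_{j-1};\Z).
\]

\begin{lemma}\label{round}
There are constants $B_m$, independent of $j$ and $S$, such that $b_S=\delta n_S$ for an admissible integral cochain $n_S$ with $\|n_S\|_m\le B_m$ for all $m\le j-2$.
\end{lemma}

\begin{proof}
Take a Thom form of the normal bundle of the immersion $S$, supported very near the zero section, and push it forward by the exponential map. This gives a closed form $\beta$, supported outside $\wt K_{j-1}$ and dual to $S$. Since $\mathrm{Area}(S)\le4\pi$ we can arrange $\int|\beta|\le5\pi$. The cocycle $\sigma\mapsto\int_\sigma\beta$ equals $b_S+\delta a_0$, where $a_0$ is a finitely supported real cochain vanishing on $\wt K_{j-1}$. Put $a=\mathsf P\beta-a_0$. Then $\delta a=b_S$. By Lemma \ref{l1} all the $\|a\|_m$ are finite, and $\|a\|_m\le5\pi C_m$ for $m\le j-2$.

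The reduction of $a$ modulo $\Z$ is a cocycle, and $\wt X$ is simply connected. So there is a real function $f$ on the vertices such that $a-\delta f$ is integral. For $t\in[0,1]$ put
\[
n_t=a-\delta f+\delta\lfloor f+t\rfloor .
\]
This is an integral cochain with $\delta n_t=b_S$. On an edge $e$ starting at $x$ its value is $\lfloor f(x)+t+a(e)\rfloor-\lfloor f(x)+t\rfloor$. Therefore $\int_0^1|n_t(e)|\,dt=|a(e)|$, and $\int_0^1\|n_t\|_m\,dt=\|a\|_m$. The set of $t$ with $\|n_t\|_m>2^{m+1}\|a\|_m$ has measure at most $2^{-m-1}$. Choose $t$ outside all these sets, and take $n_S=n_t$ and $B_m=2^{m+1}\cdot5\pi C_m$.
\end{proof}

\begin{proposition}\label{key}
For every $i$ there is $j\ge i+2$ such that for each $S\in\mathcal S_j$ we have $b_S=\delta n'_S$, where $n'_S$ is an admissible integral cochain which vanishes on $\wt K_i$.
\end{proposition}

\begin{proof}
Call an integral 1-cochain \emph{good} if it agrees on $\wt K_i$ with an admissible integral 1-cocycle on $\wt X$. The good cochains form a $\Gamma$-invariant group.

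\begin{claim}
Let $(n_k)$ be a sequence of integral 1-cochains on $\wt X$. Suppose that for every $m$ we have $\limsup_k\|n_k\|_m<\infty$, and that $\delta n_k$ vanishes on $\wt K_m$ for all large $k$. Then some $n_k$ is good.
\end{claim}

\noindent\emph{Proof of Claim.} We use induction on the integer $\ell=\limsup_k\|n_k\|_i$. If some $n_k$ vanishes on $\wt K_i$ we are done; this covers the case $\ell=0$. Otherwise we use the fact that $\wt K_i$ has finitely many orbits of edges. After passing to a subsequence and translating each $n_k$ by an element of $\Gamma$, we may assume that $n_k(e_0)\ne0$ for a fixed edge $e_0\subset\wt K_i$.

On each edge the integers $n_k(e)$ are bounded. After passing to a further subsequence they are eventually equal to an integer $z(e)$. The limit $z$ is a cocycle on $\wt X$, and $\|z\|_m\le\limsup_k\|n_k\|_m<\infty$ for all $m$. So $z$ is admissible. Its support in $\wt K_i$ is a finite set containing $e_0$, and $n_k=z$ on this set for large $k$. For such $k$,
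\[
\|n_k-z\|_i=\|n_k\|_i-\|z\|_i\le\ell-1 .
\]
The sequence $(n_k-z)$ satisfies the hypotheses of the Claim. By induction some $n_k-z$ is good, and then so is $n_k$. This proves the Claim.

\medskip
Suppose there were spheres $S_k\in\mathcal S_{j_k}$ with $j_k\to\infty$ such that no $n_{S_k}$ is good. By Lemma \ref{round} the sequence $(n_{S_k})$ would contradict the Claim. So for large $j$ and every $S\in\mathcal S_j$ there is an admissible integral cocycle $z_S$ which agrees with $n_S$ on $\wt K_i$. Take $n'_S=n_S-z_S$.
\end{proof}

\begin{corollary}\label{ml}
Let $i$ and $j$ be as in Proposition \ref{key}.

(i) The map $H_1(\wt K_i;\Q)\to H_1(\wt K_j;\Q)$ is zero.

(ii) Every class in $H^1(K_j;\Q\Gamma)$ has the same restriction to $K_i$ as some class in $H^1(X;\Q\Gamma)$.
\end{corollary}

\begin{proof}
(i) Let $\gamma$ be a 1-cycle in $\wt K_i$. Write $\gamma=\partial D$ in $\wt X$, and $D=D'+D''$ with $D'$ in $\wt K_j$ and $D''$ in $\wt X\setminus\Int\wt K_j$. Then $\gamma'=\partial D''=\gamma-\partial D'$ lies in $\wt\Sigma_j$, and it is homologous to $\gamma$ in $\wt K_j$. For $S\in\mathcal S_j$, the intersection number of $S$ and $\gamma'$ in $\wt\Sigma_j$ is, up to sign, that of $S$ and $D$ in $\wt X$. The latter is
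\[
b_S(D)=n'_S(\gamma)=0 .
\]
By Lemma \ref{cov}, $\gamma'$ bounds rationally in $\wt\Sigma_j$.

(ii) Let $a$ be a finitely supported rational 1-cocycle on $\wt K_j$, and let $\bar a$ be its extension by zero to a cochain on $\wt X$. The class of $a$ is Poincar\'e dual to a relative 3-cycle in $(\wt K_j,\wt\Sigma_j)$. The class of $\delta\bar a$ in $H^2_c(\wt X,\wt K_{j-1};\Q)$ is dual, up to sign, to the boundary of this 3-cycle, which is a 2-cycle in $\wt\Sigma_j$. By Lemma \ref{cov},
\[
\delta\bar a=\sum_S r_Sb_S+\delta a',
\]
where the sum is finite, $r_S\in\Q$, and $a'$ is finitely supported and vanishes on $\wt K_{j-1}$. Then $\bar a-a'-\sum r_Sn'_S$ is an admissible cocycle on $\wt X$ which agrees with $a$ on $\wt K_i$.
\end{proof}

\section{Splitting the fundamental group}

We keep the assumptions of Section 2, and first treat finitely generated subgroups.

\begin{proposition}\label{lvf}
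Every finitely generated subgroup of $\Gamma$ is virtually free.
\end{proposition}

\begin{proof}
Our assumptions pass to covering spaces, so we may assume that the subgroup is $\Gamma$ itself. Choose $i$ so that $\pi_1(K_i)\to\Gamma$ is onto, and let $j$ be as in Proposition \ref{key}. The 1-skeleton $\G$ of $\wt K_i$ is a connected, locally finite graph on which $\Gamma$ acts freely and cocompactly. We will construct a map $q$ as in Lemma A.1 of Appendix A.

\medskip\noindent\emph{Step 1. A chain map which kills the triangles of $\wt\Sigma_j$.} Choose an equivariant map $r$ from the 1-skeleton of $\wt K_j$ to $\G$ which sends vertices to vertices and edges to edge paths, and is the identity on $\G$. Let $V$ be the $\Q\Gamma$-module of rational 1-cycles in $\G$. The assignment $\sigma\mapsto r\partial\sigma$ is an equivariant $V$-valued 2-cocycle on $\wt\Sigma_j$. So it defines a class in $H^2(Y;V)$ for each component $Y$ of $\Sigma_j$. This class vanishes on $\pi_2(Y)$, since $r\partial$ vanishes on 2-cycles. By the exact sequence
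\[
0\to H^2(\pi_1(Y);V)\to H^2(Y;V)\to\mathrm{Hom}(\pi_2(Y),V)
\]
it comes from $H^2(\pi_1(Y);V)$. This group is zero, because $\pi_1(Y)$ is virtually free and $V$ is a rational vector space. Hence there is an equivariant map $\tau:C_1(\wt\Sigma_j;\Q)\to V$ with $\tau\partial=r\partial$ on $C_2(\wt\Sigma_j;\Q)$. Extend $\tau$ by zero to the other edges of $\wt K_j$, and put
\[
\theta=r-\tau:\ C_1(\wt K_j;\Q)\to C_1(\G;\Q).
\]
Then $\partial\theta=r\partial$, and $\theta\partial\sigma=0$ for every triangle $\sigma$ of $\wt\Sigma_j$.

\medskip\noindent\emph{Step 2. Summable cocycles.} For an edge $e$ of $\G$ let $\theta_e(c)$ be the coefficient of $e$ in $\theta(c)$. By equivariance and cocompactness $\theta_e$ is a finitely supported 1-cochain on $\wt K_j$. Its coboundary vanishes on $\wt\Sigma_j$. So the extension of $\delta\theta_e$ by zero is a finitely supported 2-cocycle $b_e$ on $\wt X$.

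Let $\mathsf W$ be Whitney's map from cochains to smooth forms [Wh, IV.27], defined with a partition of unity lifted from $X$. It is linear and equivariant, and takes finitely supported cochains to compactly supported forms. It satisfies $d\mathsf W=\mathsf W\delta$ and $\int_\sigma\mathsf Wb=b(\sigma)$. On $\wt K_j$ put
\[
z_e=\theta_e-\mathsf P\mathsf Wb_e .
\]
Then $\delta z_e=0$ and $z_{ge}(gc)=z_e(c)$ for $g\in\Gamma$. By Lemma \ref{l1}, $\|z_e\|_j<\infty$. By Corollary \ref{ml}(i), $z_e$ vanishes on every 1-cycle of $\G$.

For a vertex $x$ of $\G$ let $[e:x]$ be the coefficient of $x$ in $\partial e$, and let $\chi_x$ be the characteristic function of the set of vertices which $r$ maps to $x$. The identity $\partial\theta=r\partial$ says that $\sum_e[e:x]\,\theta_e=\delta\chi_x$. Hence $\sum_e[e:x]\,b_e=0$, and by the linearity of $\mathsf P\mathsf W$,
\begin{equation}\label{div}
\sum_e[e:x]\,z_e=\delta\chi_x .
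\end{equation}

\medskip\noindent\emph{Step 3. Conclusion.} For a 1-chain $c$ in $\G$ put $q(c)=\sum_ez_e(c)\,e$. This infinite chain is summable. Indeed $\G$ has finitely many orbits of edges $e$, and for edges $e,e'$ of $\G$ we have
\[
\sum_{g\in\Gamma}|z_{ge}(e')|=\sum_{g\in\Gamma}|z_e(g^{-1}e')|\le\|z_e\|_j .
\]
The map $q$ is equivariant and vanishes on cycles, and $\partial q(c)=\partial c$ by (\ref{div}). By Lemma A.1, $\Gamma$ is virtually free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Dunwoody's theorem [Du], a group is the fundamental group of a graph of finite groups if and only if its cohomological dimension over $\Q$ is at most one. This dimension is unchanged on passing to a subgroup of finite index, so we may assume that $X$ is oriented. We must show that the augmentation ideal $I\subset\Q\Gamma$ is a projective module.

\begin{claim}
For every $x\in I$ there is an endomorphism $\phi$ of $I$ which factors through a free module and satisfies $\phi(x)=x$.
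\end{claim}

\noindent\emph{Proof of Claim.} Choose $i$ so that $x$ is a $\Q\Gamma$-linear combination of elements $g-1$ with $g$ in the image $\Gamma_i$ of $\pi_1(K_i)$. Let $j$ be as in Proposition \ref{key}, and let $\Gamma_j$ be the image of $\pi_1(K_j)$. By Proposition \ref{lvf}, $\Gamma_j$ is virtually free, so its rational augmentation ideal is a direct summand of a finitely generated free module. Thus there are a derivation $D_0:\Gamma_j\to(\Q\Gamma_j)^m\subset(\Q\Gamma)^m$ and a $\Q\Gamma$-linear map $p:(\Q\Gamma)^m\to I$ such that $pD_0(g)=g-1$ for all $g\in\Gamma_j$.

The derivation $D_0$ defines a class in $H^1(K_j;\Q\Gamma)^m$. By Corollary \ref{ml}(ii) there is a derivation $D:\Gamma\to(\Q\Gamma)^m$ which differs from $D_0$ on $\Gamma_i$ by an inner derivation. Subtracting the latter, we may assume that $D=D_0$ on $\Gamma_i$. The assignment $g-1\mapsto D(g)$ defines a $\Q\Gamma$-linear map $I\to(\Q\Gamma)^m$. Its composition with $p$ fixes $g-1$ for all $g\in\Gamma_i$, and so it fixes $x$. This proves the Claim.

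\medskip
The rest is a standard argument for countably generated modules. Let $x_1,x_2,\dots$ generate $I$, and put $\psi_0=\mathrm{id}$. Inductively choose $\phi_k$ as in the Claim, factoring through a free module $F_k$ and fixing $\psi_{k-1}(x_k)$, and put $\psi_k=(\mathrm{id}-\phi_k)\psi_{k-1}$. Then $\psi_k(x_l)=0$ for $l\le k$. So for every $x\in I$ we have $\psi_k(x)=0$ for large $k$, and $x=\sum_k\phi_k\psi_{k-1}(x)$. Hence the identity of $I$ factors through $\bigoplus_kF_k$, and $I$ is projective.

Thus $\Gamma$ acts on a tree with finite stabilizers. If $\Gamma$ is torsion-free, the action is free and $\Gamma$ is a free group. If $\Gamma$ is finitely generated, it is virtually free by Proposition \ref{lvf}.
\end{proof}

\section{Complements of graphs and of thin sets}

\begin{proof}[Proof of Theorem \ref{top}(i)]
By Theorem \ref{main} we may pass to a finite cover and assume that $X=\Int M$, where $M$ is compact and oriented and $\pi_1(M)$ is free of rank $k$. Since $\inf R>0$, each component of $\partial M$ admits positive scalar curvature [CMM, Corollary 3.4]. So a finite system of spheres cuts $\partial M$ into punctured spherical space forms, and these spheres span $H_2(\partial M;\Q)$.

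By Lemma \ref{prim} the map $H^2_c(X;\R)\to H^2(X;\R)$ is zero. By duality so is $H_2(M;\Q)\to H_2(M,\partial M;\Q)$. Hence the same spheres span $H_2(M;\Q)$. Attach 3-handles along them, and cap all the resulting boundary 3-spheres by 4-handles. We get a manifold $N$ with $\pi_1(N)=\pi_1(M)$ and $b_2(N)=0$, whose boundary consists of $s\ge0$ spherical space forms with nontrivial fundamental groups.

Suppose that $s\ge1$. Then $b_3(N)=\dim H^1(N,\partial N;\Q)=k+s-1$, so $\chi(N)=2-2k-s$. Do surgery on $k$ disjoint circles representing a basis of $\pi_1(N)$, and then remove neighborhoods of $s-1$ disjoint arcs which join up the boundary components. The result is a simply connected smooth manifold $N'$ with connected boundary, and
\[
\chi(N')=\chi(N)+2k+(s-1)=1 .
\]
By duality $H_3(N')=0$ and $H_2(N')$ is torsion-free. So $N'$ is contractible, and $\partial N'$ is a homology sphere. But $\partial N'$ is the connected sum of our $s$ space forms, so each of them is a Poincar\'e sphere, with one of its two orientations. A nonempty connected sum of such spheres does not bound a contractible smooth 4-manifold [CMM, Proposition 4.2]. Hence $s=0$.

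Now $N$ is closed and oriented, $\pi_1(N)$ is free of rank $k$, and $\chi(N)=2-2k$. Every such 4-manifold is homotopy equivalent to $\#_k(\Sp^3\times\Sp^1)$ [Hi, Chapter 14], and homeomorphic to it if $k\le1$ [FQ, Chapter 10]. Turning the attached handles upside down, we see that $N\setminus\Int M$ is a 1-handlebody. So $X$ is diffeomorphic to the complement of a finite graph in $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{top}(ii)]
We may assume that $X$ is simply connected. Then $H^2(X;\Z)$ injects into $H^2(X;\R)$, so by Lemma \ref{prim} the map $H^2_c(X;\Z)\to H^2(X;\Z)$ is zero. If $X$ is compact, it is a homotopy sphere and we take $\Lambda=\emptyset$. Otherwise put $H^*_\infty=\varinjlim H^*(X\setminus K;\Z)$, the limit being over compact sets $K$. Duality and the exact sequence relating $H^*_c$, $H^*$ and $H^*_\infty$ give
\[
H_2(X)\cong H^2_c(X)\cong H^1_\infty,\qquad H_3(X)\cong H^1_c(X)\cong H^0_\infty/\Z .
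\]
The first group is a countable torsion-free group $A$. The second is free of countable rank $s$, since $H^0_\infty$ is the group of continuous integer functions on the space of ends.

Any simply connected open 4-manifold with these homology groups is homotopy equivalent to the wedge of a Moore space $M(A,2)$ and $s$ copies of $\Sp^3$. Indeed $\pi_2=H_2$ and $\pi_3\to H_3$ is onto, so there is a map from this wedge which induces an isomorphism in homology. It remains to realize $A$ and $s$.

Write $A$ as an increasing union of finitely generated subgroups $A_i$. Choose wedges of circles $G_i$ with $H^1(G_i)=A_i$, and maps $G_{i+1}\to G_i$ inducing the inclusions. Embed $G_1$ in $\Sp^4$ with regular neighborhood $H_1$. Inductively, perturb $G_{i+1}\to G_i\subset\Int H_i$ to an embedding, and let $H_{i+1}$ be a small regular neighborhood of its image. Then $\bigcap H_i$ is connected and its first \v Cech cohomology group is $A$. Let $\Lambda$ be its disjoint union with $s$ points, or with a convergent sequence and its limit if $s$ is infinite. Then $\Lambda$ is thin. By general position $\Sp^4\setminus\Lambda$ is simply connected, and by Alexander duality it has the required homology.
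\end{proof}

For Theorem \ref{ex} we need the effect of a conformal change on isotropic curvature. For a positive function $u$ on $(N,g)$ and a tangent 4-plane $\Pi$ put
\[
Q_\Pi(u)=-\tr_\Pi\nabla^2u-\frac{2|\nabla^\perp u|^2}{u},
\]
where $\nabla^\perp u$ is the component of $\nabla u$ normal to $\Pi$. Let $e$ be a $g$-orthonormal frame of $\Pi$. The usual formula for the curvature tensor of $\hat g=u^2g$ gives
\begin{equation}\label{conf}
\hat K(e/u)=u^{-3}\big(K(e)\,u+2Q_\Pi(u)\big).
\end{equation}
The operator $Q_\Pi$ is homogeneous of degree one. By the Cauchy-Schwarz inequality, $Q_\Pi(u+v)\ge Q_\Pi(u)+Q_\Pi(v)$.

\begin{proof}[Proof of Theorem \ref{ex}]
Let $K(e)\ge\kappa>0$ on $N$, and write $\Lambda=\bigcap H_i$ as in the definition. Fix numbers $\lambda_k\ge4^k$ $(k\ge1)$ with $\sum\lambda_k^{-1}\le\kappa/4$. We construct diffeomorphisms $\Phi_i$ of $N$ inductively, starting from $\Phi_0=\mathrm{id}$.

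Put $H'_i=\Phi_{i-1}(H_i)$. This handlebody is a regular neighborhood of a finite graph $G_i$. Each edge of $G_i$ extends to a smooth embedded circle in $\Int H'_i$, so $G_i$ is covered by finitely many such circles. We number the circles of all the stages consecutively as $c_1,c_2,\dots$. For each circle $c_k$ of stage $i$, apply Lemma B.1 of Appendix B with $U=\Int H'_i$ and $\lambda=\lambda_k$, and call the resulting function $v_k$. Let $U_i$ be the union of the resulting neighborhoods $U'$. It is a neighborhood of $G_i$. So there is a diffeomorphism $\varphi_i$, supported in $\Int H'_i$, which maps $\Phi_{i-1}(H_{i+1})$ into $U_i$. Put $\Phi_i=\varphi_i\Phi_{i-1}$. Then $H'_{i+1}\subset U_i\subset\Int H'_i$.

Since $\Phi_i=\Phi_{i-1}$ outside $H_i$, the $\Phi_i$ converge to a diffeomorphism from $N\setminus\Lambda$ onto $N\setminus\Lambda'$, where $\Lambda'=\bigcap H'_i$. On $N\setminus\Lambda'$ put
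\[
u=1+\sum_kv_k,\qquad \hat g=u^2g .
\]
On a compact set all but finitely many $v_k$ are constant and at most $\lambda_k^{-1}$, so $u$ is smooth. A divergent path crosses $H'_i\setminus\Int H'_{i+1}$ for all large $i$, and each crossing has $\hat g$-length at least one. So $\hat g$ is complete. By (\ref{conf}) and the superadditivity of $Q_\Pi$,
\[
u^3\hat K\ \ge\ \kappa+2\sum_k\big(\lambda_kv_k^3-\lambda_k^{-1}\big)\ \ge\ \frac\kappa2+2\sum_k4^kv_k^3 .
\]
Jensen's inequality with weights $2^{-k}$ gives $(\sum v_k)^3\le\sum4^kv_k^3$, and hence $u^3\le4(1+\sum4^kv_k^3)$. Therefore $\hat K\ge\min\{\kappa/8,1/2\}$.
\end{proof}

\section*{Appendix A}

The proof of the following lemma verifies Manning's bottleneck condition. Conditions of this kind are also used to obtain virtually free groups in [RW].

\begin{lemmaA}
Let $\Gamma$ act freely and cocompactly on a connected, locally finite graph $\G$. Suppose that there is an equivariant linear map $q$ from finite 1-chains to summable real 1-chains which vanishes on finite cycles and satisfies $\partial q(c)=\partial c$. Then $\Gamma$ is virtually free.
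\end{lemmaA}

\begin{proof}
For a path $\gamma$ the chain $q(\gamma)$ depends only on the endpoints $x,y$ of $\gamma$. Pairing $\partial q(\gamma)=y-x$ with the bounded 1-Lipschitz function $\min\{d(x,\cdot),d(x,y)\}$ shows that
\[
\|q(\gamma)\|_{\ell^1}\ge d(x,y).
\]
For a set $E$ of edges write $\|\cdot\|_E$ for the $\ell^1$ norm over $E$. Let $k(e',e)$ be the absolute value of the coefficient of $e$ in $q(e')$, and put
\[
\varepsilon(t)=\sup_e\sum_{e':\,d(e,e')\ge t}\big(k(e,e')+k(e',e)\big),\qquad t\in\R .
\]
The kernel $k$ is $\Gamma$-invariant and summable in its second variable, and there are finitely many orbits of edges, all free. So $k$ is summable in its first variable too. Hence $\varepsilon$ is bounded and non-increasing, and $\varepsilon(t)\to0$ as $t\to\infty$.

Choose $D\ge1$ with $\varepsilon(D)\le1/4$. Let $M$ bound the number of edges at distance less than $D$ from a vertex. Then choose an integer $L\ge1$, and after it a number $\varrho\ge L$, such that
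\[
2M\sum_{i=0}^L\varepsilon(i-D-1)\le\frac L2,\qquad (2L+1)M\,\varepsilon(\varrho-L-D-1)<L .
\]

Let $\gamma$ be a geodesic between two vertices, and let $o$ be a vertex on $\gamma$. We claim that every path with the same endpoints comes within distance $\varrho$ of $o$. We may assume that $o$ is at distance at least $L$ from both endpoints. Let $\gamma_0$ be the subsegment of length $2L$ centered at $o$. Let $E$ be the set of edges at distance less than $D$ from $\gamma_0$; it has at most $(2L+1)M$ elements. Then
\[
\|q(\gamma_0)\|_E\ge2L-2L\,\varepsilon(D)\ge\tfrac32L .
\]
Each $e\in E$ is at distance less than $D$ from some vertex of $\gamma_0$. If that vertex is at distance $i$ from the nearer end of $\gamma_0$, then $e$ is at distance at least $i-D-1$ from every edge of $\gamma\setminus\gamma_0$. There are at most two such vertices for each $i\in\{0,\dots,L\}$. By the choice of $L$ we get $\|q(\gamma-\gamma_0)\|_E\le L/2$, and so $\|q(\gamma)\|_E\ge L$.

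If some path with the same endpoints stayed at distance more than $\varrho$ from $o$, there would be a simple edge path $\gamma'$ doing so. Its edges would be at distance at least $\varrho-L-D-1$ from those of $E$. By the choice of $\varrho$ we would have $\|q(\gamma')\|_E<L$, which is impossible since $q(\gamma')=q(\gamma)$. This proves the claim.

By Manning's criterion [M, Theorem 4.6], the claim implies that $\G$ is quasi-isometric to a tree. A finitely generated group which is quasi-isometric to a tree is virtually free; see [DK, Chapter 20].
\end{proof}

\section*{Appendix B}

\begin{lemmaB}
Let $(N,g)$ be a closed Riemannian manifold of dimension $n\ge4$. Let $c$ be a smooth embedded circle in an open set $U\subset N$, and let $\lambda\ge1$. Then there are a smooth function $v>0$ on $N$ and a neighborhood $U'\subset U$ of $c$ such that

(i) $v$ is constant and at most $\lambda^{-1}$ outside $U$;

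(ii) $Q_\Pi(v)\ge\lambda v^3-\lambda^{-1}$ for every tangent 4-plane $\Pi$;

(iii) $\int_\gamma v\ge1$ for every path $\gamma$ from $N\setminus U$ to $U'$.
\end{lemmaB}

\begin{proof}
Let $r$ be the distance to $c$. For a small parameter $\mu>0$ put
\[
\rho=\sqrt{r^2+\mu^2},\qquad s=\log\frac1\rho,\qquad F=\frac1{\rho\sqrt s},\qquad p=1-\frac1{2s}.
\]
Differentiating with respect to $\rho$ we have $\rho F'/F=-p$ and $\rho^2F''/F=p^2+p+\frac1{2s^2}$.

Along $c$ the Hessian of $r^2/2$ is the projection onto the normal space. So near $c$ its trace on any 4-plane is at least $3-Cr$. Also $\rho\nabla^2\rho=\nabla^2(r^2/2)-d\rho\otimes d\rho$ and $|\nabla\rho|\le1$. Let $t\in[0,1]$ be the squared length of the projection of $\nabla\rho$ to $\Pi$. When $\rho$ is small we obtain
\[
\frac{\rho^2Q_\Pi(F)}F\ \ge\ -\Big(p^2+p+\frac1{2s^2}\Big)t+p(3-t)-2p^2(1-t)-C\rho .
\]
The right hand side is affine in $t$. At $t=0$ it equals $p(3-2p)-C\rho$, and at $t=1$ it equals $\frac1{2s}-\frac3{4s^2}-C\rho$. Since $\rho=e^{-s}$, both values are at least $\frac1{4s}$ when $s$ is large. So there is $r_0>0$ such that
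\[
Q_\Pi(F)\ge\frac F{4s\rho^2}=\frac{F^3}4\qquad\text{for }r\le2r_0\text{ and }\mu\le r_0 .
\]
We may assume that $\{r\le2r_0\}$ is a tubular neighborhood contained in $U$.

Let $\chi$ be a cutoff function equal to $1$ on $\{r\le r_0\}$ and supported in $\{r<2r_0\}$. Put $v=\epsilon(\chi F+1-\chi)$ with $\epsilon>0$. On $\{r\le r_0\}$ we have $Q_\Pi(v)\ge v^3/(4\epsilon^2)$. On $\{r\ge r_0\}$ the function $v/\epsilon$ has a $C^2$ bound and a positive lower bound which do not depend on $\mu$. So there $v\le C\epsilon$ and $Q_\Pi(v)\ge-C\epsilon$. Thus (i) and (ii) hold for a small $\epsilon$ which is independent of $\mu$.

Finally $\int_0^{r_0}F\,dr\to\infty$ as $\mu\to0$. So we can choose $\mu$, and then $r_1\in(0,r_0)$, with $\epsilon\int_{r_1}^{r_0}F\,dr\ge1$. Then (iii) holds with $U'=\{r<r_1\}$.
\end{proof}

\end{document}
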